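\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Ncirc}{\overset{\circ}{\mathcal{N}}}
\newcommand{\Veff}{V_{\mathrm{eff}}}

\begin{document}

\title{Limiting Laws of Linear Eigenvalue Statistics\\
for Matrix Models with Smooth Potentials:\\ a Transition at $\beta=2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We ask whether the global fluctuations of a $\beta$ Matrix Model
with a smooth potential are governed by the support of its Density of States
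alone. Assuming that the support consists of $q$ intervals and that the
effective potential is positive outside it, we show first that this is so for
$\beta\le 2$ as soon as the density is positive almost everywhere on the
support. Every limiting law is then the convolution of a Gaussian and a
discrete Gaussian law, and for $q=1$ the Central Limit Theorem holds. We show
next that this is false for every $\beta>2$. There are $C^\infty$ potentials
with connected support, whose density vanishes inside it only on a Cantor set of
any prescribed dimension in $(2/\beta,1)$, and for which both the Central Limit
Theorem and the universal formula for the variance fail. For quaternion
matrices the middle-third Cantor set is an example. Zero sets of dimension less
than $2/(\beta+2)$ have no effect.
\end{abstract}

\section{Introduction}

\noindent Fix $\beta>0$ and a potential $V\in C^\infty(\R)$ such that
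$V(\lambda)\ge(2+\delta)\log|\lambda|$ for some $\delta>0$ and all large
$|\lambda|$. The corresponding Matrix Model is the probability law on $\R^n$
with density proportional to
\begin{equation}
\prod_{j<l}|\lambda_j-\lambda_l|^\beta\prod_{l=1}^n e^{-n\beta V(\lambda_l)/2}.
\label{model}
\end{equation}
For $\beta=1,2,4$ it describes the eigenvalues of invariant ensembles of real
symmetric, Hermitian and quaternion self-dual matrices. We write $\cN_n$ for the
Eigenvalue Counting Measure and
\begin{equation}
\cN_n[\varphi]=\sum_{l=1}^n\varphi(\lambda_l),\qquad
\Ncirc_n[\varphi]=\cN_n[\varphi]-\E\{\cN_n[\varphi]\}
\end{equation}
for a linear eigenvalue statistic and its fluctuation.

The measure $\cN_n/n$ converges to a non-random measure
$N(d\lambda)=\rho(\lambda)d\lambda$, whose density $\rho$, the Density of
States, is continuous \cite[Ch.~11]{PS}. Put
$U^\nu(z)=\int\log|z-\lambda|\,\nu(d\lambda)$. After a constant is added to $V$,
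the measure $N$ is characterized by
\begin{equation}
\Veff:=V-2U^N\ge0\ \text{ on }\R,\qquad \Veff=0\ \text{ on }\sigma:=\mathrm{supp}\,N.
\label{EL}
\end{equation}
We assume throughout that $\sigma$ is a union of $q<\infty$ disjoint intervals,
and we set
\begin{equation}
\sigma_+=\{\lambda:\rho(\lambda)>0\},\qquad \sigma_0=\sigma\setminus\sigma_+ .
\end{equation}

The laws of $\Ncirc_n[\varphi]$ are well understood for regular potentials. This
means that $V$ is real analytic, $\Veff>0$ off $\sigma$, and $\rho$ vanishes
only at the endpoints of $\sigma$, as a square root. For $q=1$ the Central Limit
Theorem (CLT) holds for every $\beta$, with a variance that depends on $V$ only
through $\sigma$; this goes back to Johansson \cite{Jo}. For $q\ge2$ and
$\beta=2$, Pastur \cite{Pa} found that the limiting laws are in general not
Gaussian (see also \cite{BDE}). The reason is that the number of eigenvalues in
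each interval is an integer with bounded variance. Shcherbina \cite{Sh} and
Borot and Guionnet \cite{BG} then proved for all $\beta$ that these laws are
convolutions of Gaussian and discrete Gaussian laws. These results suggest a
general rule: the form of the limiting laws is determined by $\sigma$, they are
Gaussian when $\sigma$ is connected, and $\beta$ enters only as a scale factor.

How far the rule extends has remained unclear. Non-analytic potentials are
treated in \cite{BLS,LLW}. Finitely many zeros of $\rho$ of finite order are
allowed in \cite{BLS}, for test functions subject to additional linear
conditions. Both the critical case and the minimal assumptions on $V$ are listed
as unresolved in \cite{BGG}. For $\beta=2$ and a weight independent of $n$ a
natural condition is known: Breuer and Duits \cite{BD} deduce the CLT from the
Denisov--Rakhmanov theorem when the weight is positive almost everywhere on the
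interval that supports it. The analog for (\ref{model}) is that $\sigma_0$ has
Lebesgue measure zero.

In this paper we show that this condition suffices exactly when $\beta\le2$.
Theorem \ref{T1} establishes the rule, for every $q$ and all Lipschitz test
functions, in each of the following cases:
\begin{itemize}
\item[(a)] $\beta\le2$, $\Veff>0$ off $\sigma$, and $\sigma_0$ has Lebesgue
measure zero;
\item[(b)] $\beta>2$, and $\sigma_0$ has zero Hausdorff measure of dimension
$2/(\beta+2)$.
\end{itemize}
Nothing is assumed about the order of the zeros of $\rho$. Theorem \ref{T2}
shows that the rule fails for every $\beta>2$. It gives a $C^\infty$ potential
with $\sigma=[-1,1]$ and $\Veff>0$ off $\sigma$, for which $\sigma_0$ consists
of the endpoints and a Cantor set of any given dimension in $(2/\beta,1)$, and
for which a smooth statistic has a non-Gaussian limiting law. Thus real symmetric
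and Hermitian matrices obey the rule in this generality, and quaternion matrices
do not. For $\beta>2$ we do not find the exact critical dimension; it lies
between $2/(\beta+2)$ and $2/\beta$.

The mechanism is that of \cite{Pa}, repeated on all scales. A model of finite
size cannot tell a very small density from a gap. A gap of length $\ell$ forces
the counting function to take a single integer value on it, and this changes the
law by about $\ell^{2/\beta}$. The sum of these contributions over a fine cover
of a null set is small if $\beta\le2$, but need not be small if $\beta>2$. An
exponent of the same origin governs the transitions studied in physics by Schmid
\cite{Sc} and by Kane and Fisher \cite{KF}.

The paper is organized as follows. In Section 2 we show that the limiting laws
are quasi-invariant under a group of shifts of the counting function, and we use
this to compute variances. In Section 3 we find the limiting Laplace transform in
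cases (a) and (b). In Section 4 we construct the non-Gaussian laws for connected
support. Two lemmas used in Section 2 are proved in the Appendices.

\section{Variance of linear eigenvalue statistics}

\subsection{Generalities}

\noindent We recall from \cite[Ch.~11]{PS} that
\[
\pi^2\rho^2(\lambda)=\Big(\int\frac{V'(\lambda)-V'(\mu)}{\lambda-\mu}N(d\mu)
-\frac{V'(\lambda)^2}{4}\Big)_+ .
\]
Hence $\rho$ is H\"older continuous on $\R$ and smooth on $\sigma_+$, and $U^N$
is Lipschitz on $\C$. Fix $L$ such that $\Veff>0$ outside $(-L+1,L-1)$. The
probability of finding an eigenvalue outside $[-L,L]$ is exponentially small
\cite{PS,BG}. Conditioning on the complementary event therefore changes neither
the limiting laws nor the limiting moments for bounded test functions. From now
on the model is so conditioned, and test functions are defined on $[-L,L]$.

Let
\[
Q_n[f]=\int_{[-L,L]^n}\prod_{j<l}|\lambda_j-\lambda_l|^\beta
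\prod_l e^{-n\beta V(\lambda_l)/2+f(\lambda_l)}d\lambda_l ,
\]
and let $\mathbf P_f$ and $\E_f$ refer to the corresponding law, the model
\emph{tilted} by $f$. We write $Q_{n-1}[f]$ for the same integral in $n-1$
variables, with the factor $n$ in the exponent unchanged. It belongs to the model
of size $n-1$ tilted by $f-\beta V/2$. Finally, put
\[
h_n(\lambda)=\cN_n((\lambda,\infty)),\qquad
F_n[\varphi]=\log\E\{e^{\Ncirc_n[\varphi]}\},
\]
so that $\cN_n[\varphi]=n\varphi(-L)+\int\varphi'h_n$.

\begin{lemma}\label{Lcomp}
For every Lipschitz $f$ and every $\lambda$,
\[
|\E_f\{h_n(\lambda)\}-\E\{h_n(\lambda)\}|\le1+2L\|f'\|_\infty/\beta .
\]
\end{lemma}

\begin{proof}
Let $d$ be the least integer with $d\beta\ge2L\|f'\|_\infty$. We may assume that
$d<n$. Append $d$ coordinates equal to $L$ to the ordered eigenvalues of the
untilted model, and call the resulting vector $x$. Put $d$ coordinates equal to
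$-L$ in front of the ordered eigenvalues of the tilted model, and call the result
$y$. Let $p,p'$ be the densities of $x,y$ with respect to the $(n+d)$-th power of
$d\lambda+\delta_{-L}+\delta_L$. By the Holley--Preston inequality \cite{Pr}, $y$
is stochastically smaller than $x$ if
$p(x\vee y)\,p'(x\wedge y)\ge p(x)\,p'(y)$.

Passing to $x\vee y$ and $x\wedge y$ exchanges $x_i$ and $y_i$ for those
$d<i\le n$ for which $y_i>x_i$. The factors containing $V$ are only permuted. The
product $(x_j-x_i)(y_j-y_i)$, $d<i<j\le n$, does not decrease, and neither do the
factors $y_j-y_i$ with $j>n$. For each exchanged $i$, the factor $e^f$ loses at
most $e^{\|f'\|_\infty(y_i-x_i)}$, while $\prod_{j\le d}(x_i-x_j)^\beta$ gains at
least $e^{d\beta(y_i-x_i)/2L}$. So the condition holds, and
$\E_f\{h_n\}\le\E\{h_n\}+d$. Interchanging the two models gives the other bound.
\end{proof}

Since
\[
\frac{d}{dt}F_n[f+t\varphi]=\int\varphi'\big(\E_{f+t\varphi}\{h_n\}-\E\{h_n\}\big),
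\]
the lemma implies
\begin{equation}
|F_n[f]-F_n[g]|\le C(1+\|f'\|_\infty+\|g'\|_\infty)\,\|f'-g'\|_1 .
\label{equi}
\end{equation}
Every sequence of sizes therefore has a subsequence along which $F_n[\varphi]$
converges to a finite limit $F[\varphi]$ for all Lipschitz $\varphi$. \emph{We fix
such a subsequence until the end of Section 3.} The variables $\Ncirc_n[\varphi]$
then converge jointly, with all exponential moments, to variables $X[\varphi]$.
Moreover, $\E_f\{h_n\}-\E\{h_n\}$ converges weakly to a \emph{bounded} function
$R_f$, which we extend by zero outside $[-L,L]$, and
\begin{equation}
\frac{d}{dt}F[f+t\varphi]\Big|_{t=0}=\int\varphi'R_f .
\label{resp}
\end{equation}

We also need a rigidity estimate, which is proved in Appendix A.1.

\begin{lemma}\label{Lrig}
If $\|f\|_\infty\le C_0\log n$, then with $\mathbf P_f$-probability at least
$1-n^{-10}$
\[
\max_l\Veff(\lambda_l)\le Cn^{-1}\log n,\qquad
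\sup_\lambda|h_n(\lambda)-nN((\lambda,\infty))|\le C\log^2n,
\]
where $C$ depends only on $C_0$, $\beta$, $V$ and $L$.
\end{lemma}

\subsection{Shifts of the counting function}

\noindent We identify a function on $\R$ with its Poisson extension to the upper
half-plane $\C_+$, and we put
\[
\cE(u,v)=\beta\pi\int_{\C_+}\nabla u\cdot\nabla v,\qquad \cE(u)=\cE(u,u).
\]
For $\chi\in C_c^\infty(\R)$ let
\begin{equation}
A\chi(\lambda)=\beta U^{\chi'}(\lambda)
=\beta\,\mathrm{v.p.}\!\int\frac{\chi(\mu)\,d\mu}{\lambda-\mu},
\qquad\text{so that}\qquad \int u\,(A\chi)'=\cE(u,\chi).
\end{equation}
We shall see that, for suitable $\chi$, tilting by $A\chi$ has the same effect as
adding $\chi$ to $h_n$. The first case follows from the loop equation, as in
\cite{Jo,BLS}.

\begin{lemma}\label{Lloop}
Let $\chi\in C_c^\infty(\sigma_+)$, $\psi=\chi/\rho$, and let $f$ be smooth. They
may depend on $n$, provided that $\|f\|_\infty+\|A\chi\|_\infty=O(\log n)$. Then
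for every $\eta\in(0,1]$
\begin{equation}
\log\frac{Q_n[f+A\chi]}{Q_n[f]}=n\int A\chi\,dN+\int f'\chi+\frac{\cE(\chi)}2
+\Big(1-\frac\beta2\Big)\int\psi'\rho+O\Big(\frac{\mathcal R\log^4n}{n}\Big),
\label{loop}
\end{equation}
where $\mathcal R=\eta\|\psi'''\|_1+\eta^{-1}\|\psi'\|_1+\|\psi''\|_1
+\|(f'\psi)'\|_1+\|((A\chi)'\psi)'\|_1$.
\end{lemma}

\begin{proof}
Put $Y=\cN_n-nN$, $k(\lambda,\mu)=(\psi(\lambda)-\psi(\mu))/(\lambda-\mu)$ and
$g=f+tA\chi$. By (\ref{EL}),
$\beta\int k(\cdot,\mu)N(d\mu)-\beta V'\psi/2=-A\chi$. Integration by parts along
the vector field $\sum_l\psi(\lambda_l)\partial_l$ thus gives
\[
\E_g\{Y[A\chi]\}=\int g'\chi+\Big(1-\frac\beta2\Big)\int\psi'\rho
+\frac1n\E_g\Big\{\frac\beta2\iint k\,dY\,dY
+Y\Big[\Big(1-\frac\beta2\Big)\psi'+g'\psi\Big]\Big\}.
\]
We have $\iint|\partial_\lambda\partial_\mu k|\le
C(\eta\|\psi'''\|_1+\eta^{-1}\|\psi'\|_1)$. To see this, use
$k=\int_0^1\psi'(s\lambda+(1-s)\mu)ds$ for $|\lambda-\mu|\le\eta$, and
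differentiate the quotient for $|\lambda-\mu|>\eta$. Integrating by parts and
applying Lemma \ref{Lrig}, we bound the last term by
$C\mathcal Rn^{-1}\log^4n$. It remains to integrate over $t\in[0,1]$.
\end{proof}

The second case concerns the transfer of a whole eigenvalue. Call $\nu$ a
\emph{bump} if it is a smooth probability density with compact support in one
component of $\sigma_+$. The next lemma is proved in Appendix A.2.

\begin{lemma}\label{Lins}
For every bump $\nu$ there are numbers $c_n(\nu)$ such that for every smooth $f$
\[
\log Q_n[f-\beta U^\nu]=\log Q_{n-1}[f]+\int f\nu+c_n(\nu)+o(1).
\]
\end{lemma}

Let $\cX$ be the additive group of all $\chi\in C_c^\infty(\R)$ such that $\chi'$
has compact support in $\sigma_+$ and $\chi$ takes integer values outside
$\sigma_+$.

\begin{proposition}\label{Pshift}
For every $\chi\in\cX$ and every smooth $f$,
\begin{equation}
F[f+A\chi]=F[f]+F[A\chi]+\int f'\chi .
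\label{shift}
\end{equation}
\end{proposition}

\begin{proof}
It is enough to show that $F[f+A\chi]-F[f]-\int f'\chi$ does not depend on $f$.
The functions $\chi$ with this property form a group. By Lemma \ref{Lloop} it
contains $C_c^\infty(\sigma_+)$. It also contains every $\chi$ with
$\chi'=\nu_2-\nu_1$, where $\nu_1,\nu_2$ are bumps: apply Lemma \ref{Lins} to the
function $f+\beta U^{\nu_2}$, once with $\nu_1$ and once with $\nu_2$, and
subtract. These two families generate $\cX$, because for $\chi\in\cX$ the
integral of $\chi'$ over each component of $\sigma_+$ is an integer.
\end{proof}

\subsection{Asymptotic behavior of variance}

\noindent For a positive definite quadratic form $\cQ$ on $\R^M$ and a discrete
set $S\subset\R^M$, write $\theta(S)=\sum_{k\in S}e^{-\cQ(k)}$. The normalized
weights define the Gaussian law on $S$. We use the following inequalities of Regev
and Stephens-Davidowitz \cite{RS}, in which $\Lambda$ is a lattice, not
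necessarily of full rank, and $x\in\R^M$.
\begin{itemize}
\item[(G1)] The covariance matrix of the Gaussian law on $\Lambda+x$ is not
smaller than that of the Gaussian law on $\Lambda$.
\item[(G2)] The ratio $\theta(\Lambda+x)/\theta(\Lambda)$ is at most $1$. It does
not decrease if $\Lambda$ is replaced by a larger lattice or $\cQ$ by a smaller
form.
\item[(G3)] If $\cQ$ is replaced by a larger form, then, for the Gaussian law on
$\Lambda$, $\E\cos(2\pi k\cdot x)$ does not decrease, and hence $\E(k\cdot x)^2$
does not increase.
\end{itemize}
Here (G3) is the Poisson dual of the last assertion of (G2).

Let $I$ be a compact interval, and let $K$ be a union of disjoint closed
intervals $K_1,\dots,K_M$ in its interior. Let $H$ be the Hilbert space, with norm
$\cE^{1/2}$, of functions that vanish outside $I$ and are constant on each $K_i$.
For $u\in H$ put $k\cdot u=\sum_ik_i\,u|_{K_i}$, and define a matrix $\Gamma$ by
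\begin{equation}
k\cdot\Gamma k=\sup_{u\in H}\,\big(2k\cdot u-\cE(u)\big).
\label{Gamma}
\end{equation}
The \emph{pinned field} $\xi$ is the standard Gaussian field on $H$ restricted to
have integer values on $K$. That is, its component vanishing on $K$ is standard
Gaussian, and its values $m\in\Z^M$ on the $K_i$ are independent of this component
and have weights $\exp(-m\cdot\Gamma^{-1}m/2)$. By the Poisson summation formula,
for $u\in H$,
\begin{equation}
\E\,e^{t\cE(\xi,u)}=e^{t^2\cE(u)/2}\,\E\cos(2\pi t\,k\cdot u),\qquad
\mathbf{Var}\,\cE(\xi,u)=\cE(u)-4\pi^2\E(k\cdot u)^2 .
\label{dual}
\end{equation}
Here $k$ has the Gaussian law on $\Z^M$ with the form $2\pi^2k\cdot\Gamma k$. We
call the $k_i$ charges, and we put $\kappa=2/\beta$.

\begin{lemma}\label{Lcover}
Assume (a) or (b). Let $I\subset\sigma$ be an interval with endpoints in
$\sigma_+$, and let $\chi\in\cX$ be supported in its interior. Then
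$K\supset\sigma_0\cap I$ can be chosen so that $\chi$ is locally constant near $K$
and $\E(k\cdot\chi)^2$ is arbitrarily small.
\end{lemma}

\begin{proof}
We use covers by short intervals, each of which meets $\sigma_0$. Then $\chi$ is
locally constant near $K$.

\emph{Case (a).} The matrix $\Gamma$ is proportional to $1/\beta$, so by (G3) it
suffices to consider $\beta=2$. Let $[a_l,b_l]$ be the closures of the components
of $I\setminus K$, and put
\[
r_z(\lambda)=\frac1{z-\lambda},\qquad
\mathsf f(z)=\prod_l\Big(\frac{z-a_l}{z-b_l}\Big)^{1/2}
=\exp\Big(\frac12\int_{I\setminus K}\frac{d\lambda}{z-\lambda}\Big).
\]
Then for $z,w\notin I$
\begin{equation}
\E\Big\{\int r_z'\xi\int r_w'\xi\Big\}=\frac1{4(z-w)^2}
\Big(\frac{\mathsf f(z)}{\mathsf f(w)}+\frac{\mathsf f(w)}{\mathsf f(z)}-2\Big).
\label{fay}
\end{equation}
Indeed, consider the hyperelliptic curve with cuts $[a_l,b_l]$, its normalized
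holomorphic differentials $v_i$, and its Riemann theta function $\Theta$, the
$a$-cycles being taken around the cuts. The component of $\xi$ vanishing on $K$
contributes to (\ref{fay}) the normalized bidifferential of the second kind minus
$(z-w)^{-2}$. The values $m$ contribute
$\sum_{i,j}\partial_i\partial_j\log\Theta(0)\,v_i(z)v_j(w)$. By
\cite[Cor.~2.12]{Fa}, the bidifferential plus this sum is the square of the
Szeg\H{o} kernel with zero characteristic. This characteristic corresponds to the
partition of the branch points into $\{a_l\}$ and $\{b_l\}$
\cite[Ch.~IIIa]{Mu}. The square of the kernel is therefore
$(\mathsf f(z)/\mathsf f(w)+\mathsf f(w)/\mathsf f(z)+2)/(4(z-w)^2)$
\cite[p.~13]{Fa}, which gives (\ref{fay}).

As the measure of $K$ tends to zero, (\ref{fay}) tends to its value for
$K=\emptyset$. By (\ref{dual}), the variance of $\int\varphi'\xi$ never exceeds
its value for $K=\emptyset$, which is at most $C\|\varphi'\|^2_\infty$. The span
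of the $r_z$ is dense in $C^1(I)$, so this variance converges to its value for
$K=\emptyset$ for every $\varphi\in C^1(I)$. For $\varphi=A\chi$ that value is
$\cE(\chi)$, and (\ref{dual}) gives $\E(k\cdot\chi)^2\to0$.

\emph{Case (b).} Put $s=\kappa/(1+\kappa)=2/(\beta+2)$, and choose a cover whose
half-lengths satisfy $\sum r_i^s<\varepsilon$. We use a version of the ball
construction of \cite{Je,Sa}. First dilate each interval slightly about its
center. Then let a parameter $\tau$ increase from $0$ to $1$, with the following
rules. An interval of half-length $r\ge\tau$ stays at rest. An interval with
$r<\tau$ is dilated about its center so that $r\tau^{s-1}$ stays constant.
Intervals that touch are merged. The sum of $r\max(r,\tau)^{s-1}$ is constant
between mergers and does not increase at a merger. Hence $\sum r<\varepsilon$ at
$\tau=1$. For small $\varepsilon$ the final intervals lie inside $I$, and $\chi$
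is constant on each of them.

A dilation by a factor $e^t$ sweeps out a half-annulus in $\C_+$, and these
half-annuli are disjoint. Consider the function that equals $1$ inside such a
half-annulus, equals $0$ outside it, and in between is linear in the logarithm of
the distance to the center. Its Dirichlet integral is $\pi/t$, and its trace
belongs to $H$. Using linear combinations of these traces in (\ref{Gamma}), we
obtain
\[
2\pi^2k\cdot\Gamma k\ge\kappa\sum_{\text{dilations}}t\,p^2 ,
\]
where $p$ is the total charge in the dilated interval. By (G3) we may replace the
form on the left by that on the right.

For an interval of the construction, let $c(p)$ be the total weight, coming from
the dilations performed so far, of the charge configurations in it with sum $p$. A
dilation multiplies $c(p)$ by $e^{-\kappa tp^2}$, and a merger convolves two such
sequences. So $c$ is even and log-concave, and $\alpha=c(1)/c(0)\le1$. A dilation
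multiplies $\alpha$ by $e^{-\kappa t}$. At a merger $\alpha\le\alpha'+\alpha''$:
in $\sum_pc'(p)c''(1-p)$ use $c'(p)\le\alpha'c'(p-1)$ for $p\ge1$ and
$c''(1-p)\le\alpha''c''(-p)$ for $p\le0$. Since $\kappa(1-s)=s$, the ratio
$\alpha\tau/r$ is constant while an interval grows. Thus
$\alpha\le\min(1,r/\tau)$ at all times. At $\tau=1$ the total charges of the
intervals are independent and symmetric, and $c(p)/c(0)\le\alpha^{|p|}$.
Therefore $\E(k\cdot\chi)^2\le C\|\chi\|_\infty^2\,\varepsilon$.
\end{proof}

\begin{proposition}\label{Pvar}
Assume (a) or (b). For every smooth $f$ and every $u\in C_c^\infty$ supported in
the interior of $\sigma$,
\begin{equation}
\int(Au)'R_f=\int f'u .
\label{weak}
\end{equation}
\end{proposition}

\begin{proof}
Let $I,\chi,K$ be as in Lemma \ref{Lcover}. We first show that, under the limiting
law tilted by any smooth $f$,
\begin{equation}
\mathbf{Var}\{X[A\chi]\}\ge\cE(\chi).
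\label{lower}
\end{equation}
Let $H_0\subset H$ be a finite-dimensional space of smooth functions that are
supported inside $I$ and locally constant near $K$. We require that $H_0$ contain
$\chi$ and realize all values on the $K_i$. Its elements with integer values on
$K$ form a closed subgroup $G_0\subset\cX$. Define a random $\zeta\in H_0$ by
$\cE(\zeta,v)=X[Av]$, $v\in H_0$, and let $\mathsf P$ be its tilted law.

By (\ref{shift}), for $v\in G_0$ the law of $\zeta+v$ is proportional to
$e^{\cE(\zeta,v)}\mathsf P(d\zeta)$. So translation by $v$ multiplies
$e^{\cE(\zeta)/2}\mathsf P(d\zeta)$ by a positive character of $G_0$. Hence
$e^{\cE(\zeta-b)/2}\mathsf P(d\zeta)$ is $G_0$-invariant for a suitable
$b\in H_0$. In other words, $\mathsf P$ is a mixture of the Gaussian measures
$e^{-\cE(\zeta-b)/2}$ on the cosets of $G_0$. On each coset the component
vanishing on $K$ is Gaussian, and the orthogonal component is independent of it
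and has the Gaussian law on a shifted lattice. By (G1), the variance in
(\ref{lower}) is at least the variance (\ref{dual}), with $\Gamma$ computed in
$H_0$. Let $H_0$ exhaust $H$ and apply Lemma \ref{Lcover}. This proves
(\ref{lower}).

Now put $g(t)=F[f+tA\chi]$. By (\ref{lower}), $g''\ge\cE(\chi)$. By
(\ref{shift}),
\[
g(t+1)=g(t)+F[A\chi]+\int f'\chi+t\,\cE(\chi),
\]
so the mean of $g''$ over any unit interval is $\cE(\chi)$. Hence
$g''\equiv\cE(\chi)$, and $g'(0)=\int f'\chi+F[A\chi]-\cE(\chi)/2$. For $f=0$ we
have $g'(0)=0$, so $F[A\chi]=\cE(\chi)/2$. In view of (\ref{resp}), this proves
(\ref{weak}) for $u=\chi$.

By linearity, (\ref{weak}) holds for every $u$ supported in the interior of
$\sigma$ whose derivative vanishes near $\sigma_0$. Since $\sigma_0$ is a closed
null set, a general $u$ is a limit of such functions $u_j$ with $u_j'\to u'$ in
$L^2$. Then $(Au_j)'\to(Au)'$ in $L^2$, and (\ref{weak}) follows because $R_f$ is
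bounded.
\end{proof}

\section{Limiting laws}

\noindent Let $G$ be the Green function of the domain
$D=\C\setminus(\R\setminus\mathrm{int}\,\sigma)$, with singularity $-\log|z-w|$.
Let $\omega_l$, $l=1,\dots,q-1$, be the harmonic measure in $D$ of the $l$-th
bounded gap of $\sigma$. It equals $1$ on this gap and $0$ on the rest of
$\R\setminus\sigma$. Put
\begin{equation}
\cV[\varphi]=\frac1{\beta\pi^2}\int_\sigma\!\int_\sigma
G(\lambda,\mu)\varphi'(\lambda)\varphi'(\mu)\,d\lambda\,d\mu,\quad
w_l[\varphi]=\int\varphi'\omega_l,\quad B_{jl}=\cE(\omega_j,\omega_l).
\end{equation}
These quantities depend only on $\sigma$ and $\beta$. For $q=1$, $\cV$ is the
universal variance of \cite{Jo}.

\begin{theorem}\label{T1}
Assume (a) or (b). For every sequence of sizes there are a subsequence and a point
$x\in\R^{q-1}$ with the following property. For every bounded Lipschitz
$\varphi$, the variable $\Ncirc_n[\varphi]$ converges along the subsequence, in
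distribution and with all moments, to a law whose Laplace transform is given by
\begin{equation}
F[\varphi]=\frac12\cV[\varphi]+\log\E\,e^{(m-\E m)\cdot w[\varphi]} .
\label{main}
\end{equation}
Here $m\in\Z^{q-1}$ has weights proportional to $\exp(-(m-x)\cdot B(m-x)/2)$. In
particular, if $q=1$, then $\Ncirc_n[\varphi]$ converges along all $n$ to the
centered Gaussian law with variance $\cV[\varphi]$.
\end{theorem}

We do not compute $x$ as a function of $n$. For regular potentials it is known
\cite{Pa,Sh,BG}.

\subsection{Eigenvalues in the gaps}

\noindent In case (b) we have not assumed that $\Veff>0$ off $\sigma$. The reason
is that for $\beta>2$ the gaps are empty even where $\Veff$ vanishes, a fact that
is essential in Section 4. The power of $n$ behind it was found in \cite{FGSW}
for a regular support with an isolated additional zero of $\Veff$.

\begin{lemma}\label{Lgap}
Assume (a) or (b). If $f$ is smooth and $J\subset[-L,L]\setminus\sigma$ is
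compact, then $\E_f\{\cN_n(J)\}\to0$.
\end{lemma}

\begin{proof}
In case (a) this follows from Lemma \ref{Lrig}. Let $\beta>2$. For a probability
measure $\nu$ on $[-L,L]$ put
\[
\Phi(\nu)=\log\frac{Q_{n-1}[f+\beta U^\nu]}{Q_n[f]}-n\beta\int U^Nd\nu .
\]
The probability density of one eigenvalue is
$\exp(\Phi(\delta_\lambda)-n\beta\Veff(\lambda)/2+f(\lambda))$. In particular,
$\int_\sigma e^{\Phi(\delta_\lambda)}d\lambda\le C$. By H\"older's inequality
$\Phi$ is convex, so for a probability density $\nu$ on $\sigma$
\begin{equation}
\Phi(\nu)\le\int\Phi(\delta_\lambda)\nu(\lambda)\,d\lambda\le\int\nu\log\nu+C .
\label{ent}
\end{equation}

Fix a small $\varepsilon>0$ and a bump $\nu$, and put $\eta=n^{\varepsilon-1}$.
Let $\nu_t$ be a fixed smooth probability density rescaled to width $\eta$ and
centered at $t$, where $t$ ranges over a fixed compact interval in the same
component of $\sigma_+$ as $\nu$. Averaging (\ref{ent}) over $t$, we find a $t$
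with $\Phi(\nu_t)\le C$. Apply Lemma \ref{Lloop} to the model of size $n-1$, with
$\chi'=\nu_t-\nu$. Here $\mathcal R=O(1/\eta)$, $\|\psi'\|_1=O(1)$ and
$\cE(\chi)=\beta\log(1/\eta)+O(1)$. Thus
\begin{equation}
\Phi(\nu)=\Phi(\nu_t)-\tfrac12\cE(\chi)+O(1)
\le-(1-\varepsilon)\tfrac\beta2\log n+C .
\label{bumpbd}
\end{equation}

Let $\lambda\in J$. Let $\omega$ be the harmonic measure of
$\overline\C\setminus\sigma$ at $\lambda$, and $g\ge0$ the Green function of this
domain with pole at infinity. Then $\log|\lambda-\mu|\le U^\omega(\mu)+g(\lambda)$
for all $\mu$, with equality on $\sigma$. It follows that
$\Phi(\delta_\lambda)\le\Phi(\omega)$. The density of $\omega$ is smooth inside
$\sigma$ and has inverse square root singularities at the endpoints. Since
$\sigma_0$ is a null set, a partition of unity represents $\omega$ as a convex
combination of finitely many bumps, of total weight at least $1-\varepsilon$, and
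of a density with finite entropy. All bounds are uniform in $\lambda\in J$. By
convexity, (\ref{ent}) and (\ref{bumpbd}),
\[
\E_f\{\cN_n(J)\}\le C_\varepsilon\,n^{1-(1-\varepsilon)^2\beta/2},
\]
which tends to zero if $\varepsilon$ is small.
\end{proof}

\subsection{Asymptotic behavior of the Laplace transform}

\noindent We now prove Theorem \ref{T1}. By (\ref{equi}) it is enough to consider
smooth test functions.

By Lemma \ref{Lgap}, $R_f$ is constant on each bounded gap and vanishes on the two
unbounded ones. Equation (\ref{weak}) says that the Poisson extension of $R_f$ has
outward normal derivative $f'/(\beta\pi)$ in the interior of $\sigma$. The bounded
function
\[
g_f(\lambda)=\frac1{\beta\pi^2}\int_\sigma G(\lambda,\mu)f'(\mu)\,d\mu
\]
has the same property and vanishes off $\sigma$. By reflection, $R_f-g_f$ extends
to a bounded harmonic function in $D$ that is constant on each gap. By the maximum
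principle it is a linear combination of the $\omega_l$. Consequently, if
$w[\varphi]=0$, then $\int\varphi'R_f=\int\varphi'g_f$, and (\ref{resp}) gives
\begin{equation}
F[f+\varphi]=F[f]+\int\varphi'g_f+\tfrac12\cV[\varphi].
\label{gauss}
\end{equation}

Let $\varphi_l$ be a smooth function that rises from $0$ to $1$ inside the $l$-th
gap. Then $g_{\varphi_l}=0$ and $w_j[\varphi_l]=\delta_{jl}$. Put
$\Psi(s)=F[\sum_ls_l\varphi_l]$. Applying (\ref{gauss}) to
$\sum_lw_l[\varphi]\varphi_l$ and $\varphi-\sum_lw_l[\varphi]\varphi_l$, we obtain
for every smooth $\varphi$
\begin{equation}
F[\varphi]=\tfrac12\cV[\varphi]+\Psi(w[\varphi]).
\label{split}
\end{equation}

By Lemma \ref{Lgap}, $\cN_n[\varphi_l]$ is an integer with probability tending to
one. The law $\mathsf P$ of the vector $(X[\varphi_l])$ is therefore concentrated
on a translate of $\Z^{q-1}$. If $\chi\in C_c^\infty$ equals $k_l$ on the $l$-th
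gap and vanishes on the unbounded gaps, then
\begin{equation}
w_j[A\chi]=\cE(\omega_j,\chi)=(Bk)_j .
\label{Bk}
\end{equation}
For every $k\in\Z^{q-1}$ such a $\chi$ can be found in $\cX$. Then (\ref{shift})
and (\ref{split}) give
\[
\Psi(s+Bk)=\Psi(s)+s\cdot k+\mathrm{const}(k).
\]
This means that $\mathsf P(y-k)$ is proportional to $e^{y\cdot Bk}\mathsf P(y)$.
So $\mathsf P(y)$ is proportional to $e^{-y\cdot By/2+b\cdot y}$, for some $b$, on
the whole translate. Since $\mathsf P$ is centered, it is the law of $m-\E m$ for
some $x$. This proves (\ref{main}). \qed

\medskip
We note a consequence of (\ref{main}) and (\ref{Bk}). \emph{If $\chi$ has
arbitrary real values $k_l$ on the gaps, then tilting the model by $A\chi$
replaces $x$ by $x+k$.}

\section{Non-Gaussian laws for a connected support}

\noindent For $0<\gamma<1/2$ let $K^{(j)}$ be the union of the $2^j$ intervals
obtained from $[-1/2,1/2]$ by replacing, $j$ times, each interval by its two end
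subintervals of relative length $\gamma$. The Cantor set
$\mathcal C_\gamma=\bigcap_jK^{(j)}$ has Lebesgue measure zero and dimension
$\log2/\log(1/\gamma)$.

\begin{theorem}\label{T2}
Let $\beta>2$ and $\dim\mathcal C_\gamma>2/\beta$. There is a potential
$V\in C^\infty(\R)$ such that $\sigma=[-1,1]$, $\Veff>0$ off $\sigma$,
$\sigma_0=\mathcal C_\gamma\cup\{\pm1\}$, and the following holds. For some
$\varphi\in C_c^\infty(\R)$ and along some subsequence, $\Ncirc_n[\varphi]$
converges in distribution and with all moments to a non-Gaussian law whose
variance is strictly smaller than $\cV[\varphi]$.
\end{theorem}

The assumption is equivalent to $2\gamma^\kappa>1$. For $\beta=4$ it is satisfied
by $\gamma=1/3$.

\subsection{The pinned field on a Cantor set}

\noindent Fix $u\in C_c^\infty((-1,1))$ equal to $1$ near the left interval of
$K^{(1)}$ and to $0$ near the right one. For the pinned field with $I=[-1,1]$ and
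$K=K^{(j)}$, $j\ge1$, put
\[
P_j(t)=\E\cos(2\pi t\,k\cdot u).
\]
This function is $1$-periodic, because $k\cdot u$ is the total charge in the left
half of $K^{(j)}$.

\begin{lemma}\label{Lcantor}
We have $\liminf_{j\to\infty}\int_0^1P_j(t)\,dt\le(2\gamma^\kappa)^{-1}<1$.
\end{lemma}

\begin{proof}
For $k\in\R^{2^j}$ let $\cQ_j(k)$ be $\kappa$ times the minimum of
$-\iint\log|\lambda-\mu|\,\nu(d\lambda)\nu(d\mu)$ over the signed measures $\nu$
on $K^{(j)}$ that give mass $k_i$ to its $i$-th interval. This is a positive
definite form, since $K^{(j)}$ has capacity less than $1$. All lattice sums below
are taken with these forms. Let $\Lambda_j$ be the lattice of integer charges with
zero sum. Let $\Lambda_j^0$ be the sublattice on which the sum over each half of
$K^{(j)}$ is zero.

If $\sum k_i=0$, we may write $k\cdot v=\int v\,d\nu$ in (\ref{Gamma}) and take
the supremum over all functions $v$ of finite energy. This gives
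$2\pi^2k\cdot\Gamma k\le\cQ_j(k)$. Now apply (G3) twice. First add
$T(\sum k_i)^2$ to the form and let $T\to\infty$, which restricts $k$ to
$\Lambda_j$. Then pass to $\cQ_j$. After integration in $t$ we obtain
\begin{equation}
\int_0^1P_j(t)\,dt\le p_j:=\theta(\Lambda_j^0)/\theta(\Lambda_j).
\label{pj}
\end{equation}

Put $\alpha_j=\theta(\Lambda_j+e)/\theta(\Lambda_j)\in(0,1]$, where $e$ is any
unit charge. Let $e',e''$ be unit charges in the left and right halves of
$K^{(j+1)}$. The coset $\Lambda_{j+1}+e$ contains the disjoint cosets
$\Lambda^0_{j+1}+e'$ and $\Lambda^0_{j+1}+e''$.

The left half is a copy of $K^{(j)}$ contracted by $\gamma$. Hence, for charges
supported in it,
\[
\cQ_{j+1}(k)\le\cQ_j(k)+\kappa\log(1/\gamma)\Big(\sum k_i\Big)^2 .
\]
Apply (G2), first to pass to the sublattice of $\Lambda^0_{j+1}$ supported in the
left half, and then to change the form. This gives
\[
\theta(\Lambda^0_{j+1}+e')/\theta(\Lambda^0_{j+1})\ge\gamma^\kappa\alpha_j ,
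\]
and the same bound holds for $e''$. Therefore
\[
\alpha_{j+1}\ge2\gamma^\kappa p_{j+1}\alpha_j .
\]
Since $0<\alpha_j\le1$, we must have $\liminf p_j\le(2\gamma^\kappa)^{-1}$. The
lemma now follows from (\ref{pj}).
\end{proof}

By (\ref{dual}), $|P_j''|\le\cE(u)$ and $P_j(t)\ge e^{-t^2\cE(u)/2}$. So there is
a sequence $j_1<j_2<\cdots$ along which $P_j$ converges uniformly to a positive,
$1$-periodic, positive definite function $P$. By Lemma \ref{Lcantor} we can choose
it so that $\int_0^1P<1=P(0)$. Then $P$ is not constant.

\subsection{Construction of the potential}

\noindent Fix $W\in C^\infty(\R)$ that vanishes on $[-1,1]$, is positive
elsewhere, and equals $\lambda^2$ for large $|\lambda|$. Let $\rho\in C^\infty(\R)$
be a probability density supported in $[-1,1]$. By (\ref{EL}), the smooth
potential $V_\rho=2U^\rho+W$ has Density of States $\rho$ and effective potential
$W$. We take $L=3$ for all these potentials.

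We construct smooth densities $\rho_i$ and sizes $n_i\to\infty$ such that
$\rho_i$ is positive exactly on $(-1,1)\setminus K^{(j_i)}$,
\begin{equation}
\rho_i\ge(1-2^{-i})\rho_{i-1},\qquad\|\rho_i-\rho_{i-1}\|_{C^i}\le\varepsilon_i
\qquad(i\ge2),
\label{ind1}
\end{equation}
and, for the potential $V_{\rho_i}$,
\begin{equation}
\big|F_{n_i}[tAu]-t^2\cE(u)/2-\log P_{j_i}(t)\big|\le2^{-i},\qquad|t|\le i .
\label{ind2}
\end{equation}
The number $\varepsilon_i\le2^{-i}$ may be prescribed arbitrarily once the
previous steps are complete.

Let $b$ be a smooth probability density that is positive exactly on
$(-1,1)\setminus K^{(j_i)}$. Put $\tilde\rho=(1-\delta)\rho_{i-1}+\delta b$ with a
small $\delta>0$, or $\tilde\rho=b$ if $i=1$. For the potential $V_{\tilde\rho}$
the bounded gaps are the intervals of $K^{(j_i)}$, and $\sigma_0$ is finite. Thus
case (b) of Theorem \ref{T1} applies, although $\Veff$ vanishes on these gaps. It
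provides a subsequence and a point $x$.

Choose $\chi\in C_c^\infty((-1,1))$ such that $\chi'$ has compact support in
$\{\tilde\rho>0\}$ and $\chi=-x_l$ on the $l$-th gap. By the remark at the end of
Section 3, the model tilted by $A\chi$ has the limiting law (\ref{main}) with
$x=0$. This is the law of the pinned field, so (\ref{dual}) gives the limit
$t^2\cE(u)/2+\log P_{j_i}(t)$ for the test function $tAu$. On the other hand, the
tilted model of size $n$ is exactly the model with potential
$V_{\tilde\rho-\chi'/n}$. Hence $\rho_i=\tilde\rho-\chi'/n_i$ has all the required
properties if $\delta$ is small and $n_i$ is a sufficiently large member of the
subsequence.

By (\ref{ind1}), the $\rho_i$ converge in $C^\infty$ to a density $\rho$ that is
positive exactly on $(-1,1)\setminus\mathcal C_\gamma$. For fixed $n_i$, the
left-hand side of (\ref{ind2}) is continuous in the potential with respect to the
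uniform norm on $[-L,L]$. If each $\varepsilon_i$ is chosen small enough, then
(\ref{ind2}) therefore holds for $V=V_\rho$ and all $i$, with $2^{1-i}$ on the
right. Taking $\varphi\in C_c^\infty(\R)$ equal to $Au$ on $[-L,L]$, we obtain
\begin{equation}
\lim_{i\to\infty}F_{n_i}[t\varphi]=\frac{t^2}2\,\cE(u)+\log P(t).
\label{nongauss}
\end{equation}

Since $P$ is periodic and not constant, the right-hand side is not a quadratic
polynomial, so the limiting law is not Gaussian. Its variance is $\cE(u)+P''(0)$,
and $P''(0)<0$ because $P$ is positive definite and not constant. Finally, for
$\sigma=[-1,1]$ we have $g_{Au}=u$, and hence $\cV[\varphi]=\cE(u)$. This proves
Theorem \ref{T2}. \qed

\appendix
\section{Appendices}

\subsection{Rigidity of the counting function}

\noindent We prove Lemma \ref{Lrig}. The first step, which resamples a single
eigenvalue, is in the spirit of the use of Lagrange polynomials in \cite{Am}. Put
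\[
\Pi_j(z)=\prod_{l\ne j}(z-\lambda_l),\qquad u_j=\log|\Pi_j|-nU^N,\qquad
M_j=\max_\sigma u_j .
\]
The function $u_j$ is subharmonic off $\sigma$ and tends to $-\infty$ at infinity,
so $u_j\le M_j$ on $\C$. Since $U^N$ is Lipschitz, Cauchy's estimate on discs of
radius $1/n$ gives $|\Pi_j'|\le Cn\exp(M_j+nU^N)$. Hence, for $t\ge0$,
\begin{equation}
u_j(z_0)\ge M_j-t\quad\Longrightarrow\quad
u_j(z)\ge M_j-t-C\ \text{ for }|z-z_0|\le ce^{-t}/n .
\label{bern}
\end{equation}

Given the other eigenvalues, $\lambda_j$ has a density proportional to
$\exp(\beta u_j-n\beta\Veff/2+f)$. Apply (\ref{bern}) with $t=0$ at a point of
$\sigma$ where the maximum is attained. It shows that the normalizing constant is
at least $n^{-C}e^{\beta M_j}$. So, with probability at least $1-n^{-10}$,
\begin{equation}
u_j(\lambda_j)-n\Veff(\lambda_j)/2\ge M_j-C\log n\qquad\text{for all }j .
\label{nearmax}
\end{equation}
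Since $u_j\le M_j$, this proves the first assertion.

Assume (\ref{nearmax}), and let
$u=U^{\cN_n}-nU^N=u_j+\log|\cdot-\lambda_j|$. This function is superharmonic away
from the eigenvalues, and it is harmonic and equal to zero at infinity. By
(\ref{bern}), $u\ge M_j-C\log n$ on a circle about $\lambda_j$ of radius
$n^{-C}\le1/n$. The minimum principle gives
\[
u\ge\min_jM_j-C\log n
\]
outside these circles. Evaluating at infinity, we get $\min_jM_j\le C\log n$.

On the other hand, $u\le M_j+C$ for every $j$, first for $|z|\le2L$ and then
everywhere by the maximum principle. Evaluating at infinity, we get $M_j\ge-C$.
Together these bounds give $|u(z)|\le C\log n$ for $\Im z\ge1/n$, and also for
$|z|\ge2L$. The gradient estimate for harmonic functions then yields
\[
\Big|\int\frac{(\cN_n-nN)(d\mu)}{\lambda+iy-\mu}\Big|\le\frac{C\log n}{y(1+y)},
\qquad y\ge2/n .
\]

Taking the imaginary part, we obtain
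$\cN_n([\lambda-y,\lambda+y])\le C(ny+\log n)$. Integrating over $y\ge2/n$, we
obtain
\[
\Big|\int\arg(\lambda+2i/n-\mu)\,(\cN_n-nN)(d\mu)\Big|\le C\log^2n .
\]
The argument differs from $\pi\mathbf 1_{\mu>\lambda}$ by at most
$C/(1+n|\lambda-\mu|)$. By the preceding bound on $\cN_n$, the integral of this
error against $\cN_n+nN$ is $O(\log n)$. This proves the second assertion. \qed

\subsection{Adding one eigenvalue}

\noindent We prove Lemma \ref{Lins}. Fix a point $\lambda_0$ in the component of
$\sigma_+$ that carries $\nu$, and put $\eta=(\log n)^{-10}$ and
$\zeta=\lambda_0+i\eta$. Below, $c_n$ denotes various numbers that do not depend
on $f$. We first show that
\begin{equation}
\log Q_n[f-\beta\log|\zeta-\cdot|]=\log Q_{n-1}[f]+f(\lambda_0)+c_n+o(1).
\label{insert}
\end{equation}

Given $x_1<\dots<x_n$ and positive $g_1,\dots,g_n$, put $T=\sum g_i$. Define
$y_1<\dots<y_{n-1}$, $a\in\R$ and positive $v_1,\dots,v_{n-1}$ by
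\[
T\Big(\sum_i\frac{g_i}{z-x_i}\Big)^{-1}=z-a-\sum_j\frac{v_j}{z-y_j}.
\]
This is a bijection, and the $y_j$ interlace the $x_i$. The $x_i$ are the
eigenvalues of the symmetric matrix $J$, with indices $0,\dots,n-1$, whose only
nonzero entries are $J_{00}=a$, $J_{jj}=y_j$ and $J_{0j}=J_{j0}=\sqrt{v_j}$.
Writing $\Delta$ for the Vandermonde product, we have the Dixon--Anderson change
of variables \cite{An,FR}
\begin{equation}
\Delta(x)^\beta\prod_ig_i^{\beta/2-1}dx\,dg
=T^{n\beta/2-1}\Delta(y)^\beta\prod_jv_j^{\beta/2-1}dy\,dv\,da\,dT .
\label{DA}
\end{equation}
Expansion at infinity gives
\begin{equation}
\sum_ig_i|x_i-\zeta|^2=T\Big(|a-\zeta|^2+\sum_jv_j\Big).
\label{mom}
\end{equation}

Put $\phi=n\beta V/2-f$. Multiply (\ref{DA}) by
\[
\exp\Big(-\sum_i\phi(x_i)-\sum_ig_i|x_i-\zeta|^2\Big)
\]
and by the indicator of $x\in[-L,L]^n$, and normalize. Under the resulting law,
$x$ is the model tilted by $f-\beta\log|\zeta-\cdot|$. Given $x$, the numbers
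$g_i|x_i-\zeta|^2$ are independent Gamma$(\beta/2)$ variables. In the new
variables we write
\[
\sum_i\phi(x_i)=\sum_j\phi(y_j)+S_\phi,\qquad
S_\phi=\mathrm{Tr}\,\phi(J)-\sum_j\phi(y_j).
\]

For any smooth $\phi$,
\begin{equation}
|\partial S_\phi/\partial y_j|\le\tfrac12\|\phi'''\|_\infty v_j,\qquad
|\partial S_\phi/\partial v_j|\le\|\phi''\|_\infty .
\label{deriv}
\end{equation}
Indeed, the first derivative equals $\phi'(J)_{jj}-\phi'(y_j)$, and the spectral
measure of $J$ at the $j$-th basis vector has mean $y_j$ and variance $v_j$. The
second derivative equals
\[
\frac{\phi'(J)_{0j}}{\sqrt{v_j}}
=\sum_i\frac{g_i}{T}\,\frac{\phi'(x_i)-\phi'(y_j)}{x_i-y_j}.
\]

We claim that the following two conditions hold with probability tending to one:
\begin{itemize}
\item[(i)] all $y_j$ lie in $[-L+1,L-1]$, and the counting function of $y$ is
within $\log^3n$ of $nN((\lambda,\infty))$ for all $\lambda$;
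\item[(ii)] $|a-\zeta|^2+\sum_jv_j\le\eta\log n$ and
$\max_jv_j\le\eta n^{-1}\log^2n$.
\end{itemize}
Condition (i) follows from Lemma \ref{Lrig} and interlacing. By the same lemma, at
least $cn\eta$ of the $x_i$ lie within $\eta$ of $\lambda_0$, so $T\ge cn/\eta$
with probability tending to one. The left-hand side of (\ref{mom}) is $O(n)$ with
probability tending to one, which gives the first bound in (ii).

For the second bound, condition on all the new variables except $v_j$. The density
of $v_j$ is proportional to $v_j^{\beta/2-1}e^{-Tv_j-S_\phi}$ times the indicator
of $\|J\|\le L$. This indicator is non-increasing in $v_j$, and
$|\partial S_\phi/\partial v_j|\le Cn\le T/2$ by (\ref{deriv}). So $v_j$ is
stochastically smaller than $2/T$ times a Gamma$(\beta/2)$ variable, and the claim
follows.

Under (i) and (ii) the constraint $\|J\|\le L$ holds automatically. By
(\ref{deriv}), $S_f=f(a)+O(\sum v_j)=f(\lambda_0)+o(1)$. Any two vectors $y$
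satisfying (i) are at $\ell^1$ distance $O(\log^3n)$. So, again by (\ref{deriv}),
$S_{n\beta V/2}$ changes by $O(\eta\log^5n)=o(1)$ when $y$ is replaced by one
fixed such vector. The integral over the set defined by (i) and (ii) therefore
factorizes, up to a factor $e^{f(\lambda_0)+o(1)}$. The factor in $(a,v,T)$ does
not depend on $f$. The factor in $y$ is $(1+o(1))Q_{n-1}[f]/(n-1)!$, by Lemma
\ref{Lrig} for size $n-1$. This proves (\ref{insert}).

It remains to replace $\log|\zeta-\cdot|$ by $U^\nu$. On the real line,
$\log|\zeta-\cdot|$ is the potential of the Cauchy density with center $\lambda_0$
and width $\eta$. Multiply this density by a fixed cutoff equal to $1$ near
$\lambda_0$, and normalize, to obtain a bump $\nu_0$. The discarded mass is
$O(\eta)$, so the derivative of $\log|\zeta-\cdot|-U^{\nu_0}$ has norm
$O(\eta\log(1/\eta))$ in $L^1[-L,L]$. Interpolating between the two tilts and
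using Lemma \ref{Lrig}, we get
\[
\log Q_n[f-\beta\log|\zeta-\cdot|]=\log Q_n[f-\beta U^{\nu_0}]+c_n+o(1).
\]

Finally, apply Lemma \ref{Lloop} to $f-\beta U^\nu$ with $\chi'=\nu-\nu_0$. Here
$\mathcal R$ is bounded by a power of $\log n$, and
$\int f'\chi=f(\lambda_0)-\int f\nu+o(1)$. Hence
\[
\log Q_n[f-\beta U^{\nu_0}]=\log Q_n[f-\beta U^\nu]+f(\lambda_0)-\int f\nu+c_n+o(1).
\]
The last two formulas and (\ref{insert}) prove the lemma. \qed

\end{document}
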